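\documentclass[11pt]{article}

\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage{hyperref}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\pl}{\mathrm{p}_{\underline\lambda}}

\title{The Braverman--Kazhdan conjecture over finite local rings}
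\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The $\gamma$-sheaves of Braverman and Kazhdan are extended from finite fields to all finite Gorenstein local rings, such as $\mathbb{Z}/p^n$ and $\mathbb{F}_q[t]/t^n$, and their acyclicity over cosets of unipotent radicals is proved. There is no restriction on the reductive group, the parabolic subgroup, the representation of the dual group or the residue characteristic.
\end{abstract}

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

The Fourier kernel $\psi(\tr\, g)$ on $\mathrm{GL}(N)$ sums to zero over a coset $gU$ of the upper triangular unipotent group unless $g$ is upper triangular. This is true over a finite field, and it remains true over $\mathbb{Z}/p^n$ when the additive character $\psi$ is primitive.

For a reductive group $G$ over a finite field and a representation $\rho$ of its dual group, Braverman and Kazhdan \cite{BK00,BK02} replaced this kernel by a perverse sheaf, the $\gamma$-sheaf, and predicted the same vanishing in \cite[Conjecture 9.12]{BK00}. They treated semisimple rank one, and Cheng--Ng\^o \cite[Theorem 2.4]{CN16} treated $\mathrm{GL}(N)$. Chen \cite{C19,C22} proved a more general vanishing theorem for all $G$ in almost all characteristics, and Bezrukavnikov--Ionov--Tolmachov--Varshavsky \cite{BITV23} removed the restriction on the characteristic; see also \cite{LL19,BD23}. All these results concern fields. Related work beyond fields includes generic character sheaves on parahoric groups \cite{BC24}, stable functions on the graded pieces of Moy--Prasad filtrations \cite{BhC24}, and matrix Kloosterman sums modulo prime powers \cite{ETZ22}.

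Here we construct $\gamma$-sheaves, and prove their acyclicity, over every finite local ring which has a primitive additive character. This condition is already necessary for $\psi(\tr\, g)$. The case of a field is deduced from the works above. The proof for all other rings is independent of them.

Over such rings the Grothendieck--Springer map is no longer proper, and we do not use parabolic induction. Instead we obtain the $\gamma$-sheaf by quantizing a Lagrangian in $T^*G$, and acyclicity becomes a statement about Hamiltonian reduction. The Lagrangian comes from Teleman's Euler Lagrangian \cite[\S4]{T18}, a relative of the Horn uniformization \cite{K91}, through Ng\^o's homomorphism from regular centralizers \cite[\S2.1]{N10}. The relevance of that homomorphism to vanishing statements was pointed out by Ben-Zvi--Gunningham \cite{BG17}. The quantization is an $\ell$-adic counterpart of the calculus of Maslov and H\"ormander \cite{H71}, based on a geometric form of $p$-adic stationary phase \cite{DF97}. The sign in Braverman and Kazhdan's action of the Weyl group reappears in it as a Maslov local system.

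\paragraph*{Conventions}
Let $R_0$ be a finite commutative local ring of length $n$, with residue field $k_0$ of characteristic $p\neq\ell$. Let $\psi:R_0\to\overline{\mathbb{Q}}_\ell^\times$ be an additive character which is \emph{primitive}, that is, nontrivial on every nonzero ideal. Such a character exists exactly when $R_0$ is Gorenstein. Let $\ep$ generate the socle of $R_0$. Let $k$ be an algebraic closure of $k_0$, let $\cO=\mathbb{W}(k)$ be its ring of Witt vectors, and put $R=R_0\otimes_{\mathbb{W}(k_0)}\cO$. This is a local ring of length $n$ with maximal ideal $\fm$ and socle $k\ep$.

A \emph{manifold} is a smooth separated $\cO$-scheme $X$ of finite type and pure relative dimension $\dim X$. We write $X_R$ for its perfect Greenberg transform, a perfect $k$-scheme of dimension $n\dim X$ with $X_R(k)=X(R)$. We write $X_k$ for the perfected special fiber, and $x\mapsto\bar x$ for the reduction $X_R\to X_k$. Complexes are bounded constructible $\overline{\mathbb{Q}}_\ell$-complexes (see \cite{BBD82} and \cite[Appendix A]{Z17}), and Tate twists are ignored. Direct images with compact supports are often written as integrals; all such formulas are meant in families.

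Let $\cL$ be the Lang local system of $\psi$ on $\bA^1_R$, and $\cL(f)$ its pullback by a function $f$. Its pullback by $a\mapsto a\ep$ is a nontrivial Artin--Schreier sheaf $\cL_0$ on $\bA^1_k$. Since every nonzero ideal contains $\ep$, for an ideal $\fa$ and $a\in R$ we have
\begin{equation}\label{orthogonality}
\int_{y\in\fa}\cL(ay)=0\quad\text{unless }a\fa=0.
\end{equation}
Hence the Fourier transform on $\bA^j_R$ with kernel $\cL(-y\cdot\eta)[nj]$, relative to any base, has an inverse of the same form. Both are left $t$-exact by Artin's theorem, so both are $t$-exact.

\tableofcontents

\section{$\gamma$-sheaves over a finite ring}\label{statement}

Let $G$ be a split connected reductive group, defined over $\mathbb{Z}$ and regarded over $\cO$. Fix a maximal torus and a Borel subgroup $T\subset B=TU$, with Weyl group $W$. Let $\rho$ be a representation of the dual group, and let $\underline\lambda=(\lambda_1,\ldots,\lambda_r)$ be its weights, counted with multiplicity and viewed as cocharacters of $T$. Given a character $\sigma$ of $G$, one calls $\rho$ \emph{$\sigma$-positive} if $\langle\sigma,\lambda_i\rangle>0$ for all $i$. For $x\in\Gm^r$ put $\pl(x)=\prod\lambda_i(x_i)$ and $\tr(x)=\sum x_i$. The hypergeometric sheaf on $T_R$ is
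$$\Psi_\rho=(\pl)_!\,\cL(\tr)[nr].$$

Numbering the occurrences of each weight gives an action of $W$ on $\{1,\ldots,r\}$ with $\lambda_{w(i)}=w\lambda_i$. Let $\kappa(w)$ be the sign of this permutation multiplied by the sign of $w$ in $W$. Let $T^\rs\subset T$ be the open set where no root equals $1$, so that $G/T\times T^\rs$ is a $W$-torsor over the regular semisimple locus $j:G^\rs\to G$. Put
\begin{equation}\label{rs-family}
V^\rs=\big(G/T\times\pl^{-1}(T^\rs)\big)/W,\qquad q(\gamma T,x)=\gamma\,\pl(x)\,\gamma^{-1}.
\end{equation}
The action of $W$ is free, so $\kappa$ defines a rank one local system on $V^\rs_k$, which we pull back to $V^\rs_R$.

\begin{definition}
The regular semisimple $\gamma$-sheaf is the complex on $G^\rs_R$ given by
$$\Phi^\rs_\rho=q_!\big(\cL(\tr)\otimes\kappa^{\otimes n}\big)[n\dim V^\rs].$$
\end{definition}

For $n=1$ this is the restriction to $G^\rs$ of Braverman and Kazhdan's sheaf $\Phi_{G,\rho}=\mathrm{Ind}_T^G(\Psi_\rho)^W$, in which the action of $W$ on $\Psi_\rho$ is twisted by $\kappa$; see \cite[\S2]{CN16}. For the other rings we prove the following.

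\begin{theorem}\label{main}
Let $n\geq2$. For all $G$ and $\rho$ there is a conjugation equivariant perverse sheaf $\Phi_{G,\rho}$ on $G_R$, with the following properties.
\begin{enumerate}
\item We have $\Phi_{T,\rho}\simeq\Psi_\rho$ and $j^*\Phi_{G,\rho}\simeq\Phi^\rs_\rho$.
\item If $\rho$ is $\sigma$-positive, then $\Phi_{G,\rho}$ is simple or zero. In that case $\Phi_{G,\rho}\simeq j_{!*}\Phi^\rs_\rho$ whenever $\Phi^\rs_\rho\neq0$. If moreover the weights span $X_*(T)\otimes\mathbb{Q}$, then $\Phi^\rs_\rho\neq0$ for all $p$ outside a finite set depending only on $G$ and $\rho$.
\item Let $P=LU_P$ be a standard parabolic subgroup, and let $\pi_P:G\to G/U_P$ and $i_L:L\to G/U_P$ be the natural maps. Then
$$\pi_{P,!}\Phi_{G,\rho}\simeq i_{L,*}\Phi_{L,\rho|_{\check L}}.$$
\item For convolution with compact supports, $\Phi_{G,\rho}\star\Phi_{G,\rho'}\simeq\Phi_{G,\rho\oplus\rho'}$.
\end{enumerate}
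\end{theorem}

The sheaf is given in Definition \ref{gamma}. For $n\geq 2$, the construction shows that $\Psi_\rho$ vanishes exactly when some $\lambda_i$ is divisible by $p$. In all other cases $\Phi_{G,\rho}\neq0$ by (3). The conjecture of Braverman and Kazhdan now holds in the following generality.

\begin{theorem}\label{acyclicity}
For all $n\geq1$, all $p$, $G$, $\rho$ and $P$, and every $g\in G(R)-P(R)$,
$$\mathrm{H}^*_c(gU_{P,R},\Phi_{G,\rho})=0.$$
If $n\geq2$ and $\rho$ is $\sigma$-positive, the same is true for $j_{!*}\Phi^\rs_\rho$.
\end{theorem}

For $n\geq2$ this is immediate from Theorem \ref{main}. For $n=1$ see Appendix \ref{field}. Until that appendix we assume $n\geq2$.

The hypothesis on $\psi$ cannot be weakened. For $\mathrm{GL}(2)$ and its standard representation, $\kappa$ is trivial and $j_{!*}\Phi^\rs_\rho=\cL(\tr\, g)[4n]$ for any $\psi$. If $\psi$ is trivial on $aR_0$ with $a\neq0$, this sheaf is constant on $gU_R$ for $g=\left[\begin{smallmatrix}1&0\\a&1\end{smallmatrix}\right]\notin B(R)$.

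\section{Stationary phase}

Let $\cO'$ be the discrete valuation ring obtained by adjoining $\sqrt{-1}$ to $\cO$; thus $\cO'=\cO$ for odd $p$. Let $\delta$ be a unit on a manifold $S$, or more generally a trivialization of the square of a line bundle. Its square roots form an \'etale double cover of $S\otimes\cO'[1/2]$. We call $\delta$ \emph{unramified} if this cover extends to an \'etale double cover of $S\otimes\cO'$. The extension is unique by normality, and defines a rank one local system $[\delta]$ on $S_k$ with trivial square.

This condition is automatic for odd $p$, and is \'etale local on $S$. The construction is compatible with pullbacks and products, and is unaffected by signs and by squares of units.

\begin{lemma}\label{gauss}
Let $Q$ be a quadratic form in $e$ variables over a manifold $S$, whose polar form has invertible determinant $\delta$. Then $\delta$ is unramified, and $\int_{z\in\bA^e_k}\cL_0(Q(z))\simeq[\delta][-e]$ on $S_k$.
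\end{lemma}

\begin{proof}
We may assume $e>0$ and $S_k\neq\emptyset$; then $e$ is even if $p=2$. \'Etale locally $Q$ is isomorphic to a sum $Q_0$ of forms $xy$, together with one form $z^2$ if $e$ is odd. The isometries form an $\mathrm{O}(Q_0)$-torsor. Its quotient by the connected group $\mathrm{SO}(Q_0)$ is an \'etale double cover of $S$. Over $\cO'[1/2]$ the determinant identifies this cover with the square roots of $\delta$. So $\delta$ is unramified.

The cohomology $\mathrm{H}^*_c(\bA^e_k,\cL_0(Q_0))$ is a line in degree $e$, on which $\mathrm{SO}(Q_0)$ acts trivially. It remains to see that the reflections $z\mapsto-z$ and $(x,y)\mapsto(y,x)$ act by $-1$. Their invariants are the cohomology of $\cL_0(v)$ on the quotients, which are affine spaces with coordinates $v=z^2$ and $(u,v)=(x+y,xy)$ respectively. This cohomology vanishes.
\end{proof}

\begin{lemma}\label{ideal}
There is an ideal $\fa\ni\ep$ with $\fa^2=0$ whose annihilator $\fa'$ is as follows. If $n$ is even, $\fa'=\fa$. If $n$ is odd, $\fa'=\fa+R\varpi$ with $\fm\varpi\subset\fa$ and $\varpi^2=\ep$. In both cases $\fa$ has length $\lfloor n/2\rfloor$ and $\fa'^3=0$.
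\end{lemma}

\begin{proof}
Take $\fa\ni\ep$ maximal among ideals of square zero. As $R$ is Gorenstein, the lengths of an ideal and of its annihilator add up to $n$. If $\fa'\neq\fa$, choose $\varpi\in\fa'-\fa$ with $\fm\varpi\subset\fa$. Then $\varpi^2$ lies in the socle and is nonzero by maximality, so we may assume $\varpi^2=\ep$.

The annihilator $\fa''$ of $\fa+R\varpi$ has colength one in $\fa'$; it contains $\fa$ but not $\varpi$. If $\fa''\neq\fa$, we find in the same way $\varpi'\in\fa''$ with $\varpi'^2=-\ep$. Then $\varpi+\varpi'\in\fa'-\fa$ has square zero, contradicting maximality. So $\fa''=\fa$, and the assertions follow.
\end{proof}

\begin{proposition}\label{stationary}
Let $V\to S$ be a smooth morphism of manifolds with relative \'etale coordinates $z_1,\ldots,z_e$ and a section $c$. Let $F$ be a function on $V$ such that $\partial F/\partial z=0$ along $c$, and $\delta=c^*\det(\partial^2F/\partial z^2)$ is invertible. Then $\delta$ is unramified, and on $S_R$ we have
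$$\int_{v\mapsto s,\ \bar v=c(\bar s)}\cL(F(v))\simeq\cL(F\circ c)\otimes[\delta]^{\otimes n}[-ne].$$
\end{proposition}

\begin{proof}
We may assume $z=0$ along $c$. The integral is then over $z\in\fm^{\oplus e}$, and
$$F=F\circ c+Q(z)+(\text{terms of order}\geq3),$$
where Lemma \ref{gauss} applies to $Q$. For $y\in\fa^{\oplus e}$ we have $F(z+y)=F(z)+\nabla F(z)\cdot y$. Moreover $\nabla F(z)=H(z)z$ with $H(z)$ an invertible matrix. By \eqref{orthogonality}, integration along the cosets of $\fa^{\oplus e}$ shows that only $z\in\fa'^{\oplus e}$ contributes. There the terms of order $\geq3$ vanish.

If $n$ is even, $Q$ vanishes there as well, and the domain is an affine space of dimension $ne/2$. If $n$ is odd, $Q(\varpi a+y)=\ep\,\bar Q(\bar a)$ for $y\in\fa^{\oplus e}$. Integration over $y$ gives the shift $[-(n-1)e]$, and Lemma \ref{gauss} computes the integral over $\bar a$.
\end{proof}

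\section{Quantization of Legendrians}

Let $X$ be a manifold of dimension $d$. By a \emph{Legendrian} over $X$ we mean a manifold $\Lambda$ of dimension $d$, an immersion $a\mapsto(x(a),\xi(a))$ of $\Lambda$ into $T^*X$, and a function $\tau$ on $\Lambda$ such that $d\tau$ is the Liouville form $\xi\,dx$. An example is the graph $\Gamma_f$ of $df$, with $\tau=f$.

For a morphism $\pi:X\to X'$, let $Z=Z(\Lambda,\pi)\subset\Lambda\times_{X'}T^*X'$ be the zero scheme of the section $(a,\xi')\mapsto\pi^*\xi'-\xi(a)$ of the pullback of $T^*X$. We say that $\pi$ is \emph{transverse} at the points of $Z$ where this section is transverse to zero. There $Z$ is a manifold of dimension $d'=\dim X'$, and the adjunction formula gives
\begin{equation}\label{adjunction}
(\omega_\Lambda\otimes\omega_X)|_Z\simeq\omega_Z\otimes\omega_{X'}.
\end{equation}
We need this only up to sign. Explicitly, choose frames of $T^*X$ and $T^*X'$, with determinants $\mathrm{vol}_X$ and $\mathrm{vol}_{X'}$. Let $A_1,\ldots,A_d$ be the components of the section, and let $d\xi'$ be the volume form in the fiber coordinates of $T^*X'$. Then \eqref{adjunction} is
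$$\mathrm{vol}_\Lambda\otimes\mathrm{vol}_X\mapsto\frac{\mathrm{vol}_\Lambda\wedge d\xi'}{dA_1\wedge\cdots\wedge dA_d}\otimes\mathrm{vol}_{X'}.$$
For a further morphism $\pi'$, eliminating $\xi'$ identifies $Z(Z,\pi')$ with $Z(\Lambda,\pi'\pi)$. Where $\pi$ is transverse, this respects transversality and \eqref{adjunction}.

\begin{definition}
A generating family of $\Lambda$ consists of a morphism of manifolds $q:V\to X$, a function $f$ on $V$, and an open subset $C\subset Z(\Gamma_f,q)$ along which $q$ is transverse, such that $C\to T^*X$ factors through an \'etale map $C\to\Lambda$ pulling $\tau$ back to $f$. It is called open if $C\to\Lambda$ is an open immersion.
\end{definition}

By \eqref{adjunction}, a trivialization $\nu$ of $\omega_\Lambda\otimes\omega_X$ induces a trivialization $\nu_C$ of $\omega_V^{\otimes2}|_C$.

A \emph{chart} is an open subset $\Lambda'\subset\Lambda$, together with \'etale coordinates $x_1,\ldots,x_d$ on an open set $X^\circ\supset x(\Lambda')$ and a partition $\{1,\ldots,d\}=I\sqcup J$, such that $(x_I,\xi_J)$ are \'etale coordinates on $\Lambda'$. Here $\xi=\sum\xi_jdx_j$. Charts cover $\Lambda_k$. Indeed, its tangent spaces are Lagrangian, and at a given point it suffices to choose $I$ so that the $dx_i$, $i\in I$, are a basis of the span of $dx_1,\ldots,dx_d$ in the cotangent space of $\Lambda_k$. On a chart we put
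$$\nu_\ch=dx_I\,d\xi_J\otimes dx_1\cdots dx_d.$$

Every chart underlies an open generating family. Take $V=X^\circ\times_{\bA^I}\Lambda'$, $q(y,a)=y$ and
$$f(y,a)=\tau(a)+\sum_{j\in J}\xi_j(a)\big(x_j(y)-x_j(a)\big).$$
The functions $x_1(y),\ldots,x_d(y),\xi_J(a)$ are \'etale coordinates on $V$, and
$$df=\sum_{j=1}^d\xi_j(a)\,dx_j(y)+\sum_{j\in J}\big(x_j(y)-x_j(a)\big)\,d\xi_j(a).$$
So $q$ is transverse, and $Z(\Gamma_f,q)=X^\circ\times_{\bA^d}\Lambda'$ contains $\Lambda'$ as an open subset.

We now turn to sheaves. Since $n\geq2$, the map $X_R\to X_{R/\ep}$ is a torsor under the pullback of the tangent bundle of $X_k$. We write the action as $x\mapsto x+\ep w$. For a scheme $S$ mapping to $T^*X$, put
$$X[S]=X_R\times_{X_k}S_k,\qquad\pr:X[S]\to X_R.$$
A complex $K$ on $X[S]$ is \emph{homogeneous} if
$$K(x+\ep w,a)\simeq K(x,a)\otimes\cL_0(\langle\xi(a),w\rangle).$$
This says that a certain complex on a vector bundle is pulled back from the base, so it is a local condition. For $K$ on $X[\Lambda]$ and $\pi:X\to X'$, we define a homogeneous complex on $X'[Z]$ by
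$$(\pi_\sharp K)(x',a,\xi')=\int_{\bar x=x(a),\ \pi(x)+\ep w'=x'}K(x,a)\otimes\cL_0(\langle\xi',w'\rangle)[2d'],$$
the integral being over $(x,w')$.

\begin{lemma}\label{sharp}
Let $K$ be a homogeneous complex on $X[\Lambda]$.
\begin{enumerate}
\item We have $\pi'_\sharp\pi_\sharp K\simeq(\pi'\pi)_\sharp K$.
\item We have $\pr_!\pi_\sharp K\simeq\pi_!\pr_!K$.
\item If $K\neq0$, then $\pr_!K\neq0$. If $K$ is perverse and $\Lambda$ is affine, then $\pr_!K$ is perverse. If $K$ is simple perverse and $\Lambda$ is closed in $T^*X$, then $\pr_!K$ is simple.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The left side is an integral over $(x,w',w'')$. After substituting $w''+d\pi'(w')$ for $w''$, the variable $w'$ is free, and its integration cancels the shift $[2d']$.

(2) Form the integral defining $\pi_\sharp K$ for all $(a,\xi')$ in $\Lambda\times_{X'}T^*X'$. A tangent vector $w$ acts on the domain of integration by $(x,w')\mapsto(x+\ep w,w'-d\pi(w))$. This multiplies the integrand by $\cL_0(\langle\xi(a)-\pi^*\xi',w\rangle)$, so the integral vanishes outside $Z_k$. We may therefore compute $\pr_!\pi_\sharp K$ by integrating over all $(a,\xi')$. Integration over $\xi'$ forces $w'=0$ and cancels the shift, leaving $\pi_!\pr_!K$.

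(3) Extend $K$ by zero to $X[T^*X]$. This preserves perversity if $\Lambda$ is affine \cite[4.1.3]{BBD82}, and simplicity if $\Lambda$ is closed. Over an open subset of $X_{R/\ep}$ on which the torsor $X_R$ is trivial, we have $K=K_0\otimes\cL_0(\langle\xi,w\rangle)$ with $K_0$ a complex on the vector bundle $X_{R/\ep}\times_{X_k}T^*X_k$. There $\pr_!K$ is the Fourier--Deligne transform of $K_0[-d]$. This proves the assertions locally on $X_{R/\ep}$. Simplicity follows globally because the image of the support of a simple $K$ is irreducible.
\end{proof}

For a generating family, $\cL(f)$ is homogeneous on $V[\Gamma_f]=V_R$, and we put
$$K_C=q_\sharp\big(\cL(f)[n\dim V]\big)\big|_{X[C]}.$$
If $C$ maps into a chart, the coordinates $x_j$ identify $X[C]$ with a closed subscheme of $\bA^d_R\times C_k$. We also have the closed embedding
$$\iota:C_R\to\bA^I_R\times\bA^J_R\times C_k,\qquad c\mapsto(x_I(c),\xi_J(c),\bar c).$$

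\begin{proposition}\label{local}
Suppose that $C$ maps into a chart. Then $\delta=(\nu_\ch)_C$ is unramified. Zariski locally on $C_k$, the Fourier transform of $K_C\otimes[\delta]^{\otimes n}$ in the variables $x_J$ is isomorphic to
$$\iota_*\cL\Big(\tau-\sum_{j\in J}\xi_jx_j\Big)[nd].$$
\end{proposition}

\begin{proof}
Since $C\to\bA^I$ is smooth, $x_I\circ q$ is smooth near the image of $C$. Locally we complete it to \'etale coordinates $(x_I,z)$ on $V$, with $e=\dim V-|I|$ variables $z$. Put $F(v,\eta)=f(v)-\sum_{j\in J}\eta_jx_j(q(v))$. The equations of $Z(\Gamma_f,q)$ are
$$\xi_I=\frac{\partial F}{\partial x_I}(v,\xi_J),\qquad\frac{\partial F}{\partial z}(v,\xi_J)=0.$$
As $(x_I,\xi_J)$ are \'etale coordinates on $C$, the matrix $\partial^2F/\partial z^2$ is invertible there. By \eqref{adjunction},
$$\delta=\pm\det(\partial^2F/\partial z^2)\,(dx_I\,dz)^{\otimes2}.$$

Up to the shift $[n\dim V+2d+n|J|]$, the Fourier transform of $K_C$ at $(y_I,\eta,c)$ is
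$$\int_{\bar v=v(c),\ x_I(q(v))+\ep w_I=y_I}\cL(F(v,\eta))\otimes\cL_0\big(\xi_I(c)\cdot w_I+(\xi_J(c)-\bar\eta)\cdot w_J\big),$$
the integral being over $(v,w_I,w_J)$. Integration over $w_J$ forces $\bar\eta=\xi_J(c)$, so the transform is supported on the image of $\iota$. Next substitute $v'=v+\ep\sum_{i\in I}w_i\,\partial/\partial x_i$. The integrand becomes $\cL(F(v',\eta))$, the constraint becomes $x_I(q(v'))=y_I$, and $w_I$ is free. The integrations over $w_I$ and $w_J$ together cancel the shift $[2d]$.

What is left is the integral of Proposition \ref{stationary} for $V\times_{\bA^I}C\to C$, its tautological section, and the function $F(v,\xi_J(c))$. The critical value is $\tau-\sum_J\xi_jx_j$, and $n\dim V+n|J|-ne=nd$. Both assertions follow.
\end{proof}

From now on $\Lambda_k$ is assumed to be irreducible or empty. An \emph{orientation} of $\Lambda$ is a trivialization $\nu$ of $\omega_\Lambda\otimes\omega_X$ such that $\nu_C$ is unramified for every generating family. For odd $p$ every trivialization is an orientation.

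\begin{lemma}\label{one-family}
If $\nu_C$ is unramified for one generating family with $C_k\neq\emptyset$, then $\nu$ is an orientation.
\end{lemma}

\begin{proof}
By Proposition \ref{local}, over a chart, $\nu_C$ is unramified if and only if the unit $\nu/\nu_\ch$ becomes unramified on $C$. The hypothesis therefore shows that, for every chart, $\nu/\nu_\ch$ is unramified near the generic point of $\Lambda_k$. By Zariski--Nagata purity on the regular scheme $\Lambda\otimes\cO'$, it is unramified on the whole chart. The same equivalence now applies to all generating families.
\end{proof}

\begin{proposition}\label{quantization}
Let $(\Lambda,\nu)$ be an oriented Legendrian with $\Lambda_k\neq\emptyset$. There is a homogeneous simple perverse sheaf $\cK_\Lambda$ on $X[\Lambda]$, nonzero over every nonempty open subset of $\Lambda_k$, such that
$$\cK_\Lambda|_{X[C]}\simeq K_C\otimes[\nu_C]^{\otimes n}$$
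for every open generating family. A complex isomorphic to $\cK_\Lambda$ Zariski locally on $\Lambda_k$ is isomorphic to $\cK_\Lambda$.
\end{proposition}

\begin{proof}
Let $\Lambda'\subset\Lambda$ be open with $\Lambda'_k\neq\emptyset$. Call a complex on $X[\Lambda']$ \emph{generic} if it is a simple perverse sheaf which is nonzero over every nonempty open subset of $\Lambda'_k$. Any two such subsets meet, so this property is Zariski local. A generic complex is the intermediate extension of its restriction over any of them. Hence two generic complexes which are isomorphic over one of them are isomorphic.

By Proposition \ref{local}, $K_C\otimes[\nu_C]^{\otimes n}$ is locally the inverse Fourier transform of
$$\iota_*\cL\Big(\tau-\sum_{j\in J}\xi_jx_j\Big)\otimes[\nu/\nu_\ch]^{\otimes n}[nd].$$
So it is generic, and it is locally independent of the family. Let $\cK_\Lambda$ be its intermediate extension for one open family with $C_k\neq\emptyset$. All the assertions follow, since open families cover $\Lambda_k$ and homogeneity is local.
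\end{proof}

\begin{definition}
The quantization of an oriented Legendrian is the complex $\cQ(\Lambda)=\pr_!\cK_\Lambda$ on $X_R$. If $\Lambda_k=\emptyset$, both $\cK_\Lambda$ and $\cQ(\Lambda)$ are zero.
\end{definition}

It is unchanged when $\nu$ is multiplied by a sign or by the square of a unit. If $\Gamma_f$ is oriented by the square of a volume form, the family $q=\mathrm{id}$ gives $\cQ(\Gamma_f)\simeq\cL(f)[nd]$. Products of families give $\cQ(\Lambda\times\Lambda')\simeq\cQ(\Lambda)\boxtimes\cQ(\Lambda')$.

\begin{proposition}\label{functoriality}
Let $\Lambda$ be an oriented Legendrian over $X$, and let $\pi:X\to X'$ be transverse along all of $Z=Z(\Lambda,\pi)$. Assume that $Z\to T^*X'$ is an immersion and that $Z_k$ is irreducible or empty. Then $\tau$ and \eqref{adjunction} make $Z$ an oriented Legendrian $\pi_*\Lambda$, and
$$\pi_!\cQ(\Lambda)\simeq\cQ(\pi_*\Lambda).$$
\end{proposition}

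\begin{proof}
The two Liouville forms agree on $Z$, so $Z$ is a Legendrian. If $(V,q,f,C)$ is an open generating family of $\Lambda$, then $(V,\pi q,f,C\times_\Lambda Z)$ is one of $Z$. The trivialization of $\omega_V^{\otimes2}$ attached to it is the pullback of $\nu_C$. Thus $Z$ is oriented, by Lemma \ref{one-family}. By Lemma \ref{sharp}(1), $\pi_\sharp\cK_\Lambda$ and $\cK_Z$ are isomorphic over each $C\times_\Lambda Z$. Hence they are isomorphic by Proposition \ref{quantization}, and we conclude by Lemma \ref{sharp}(2).
\end{proof}

\section{Teleman's Euler Lagrangian}

We identify $T^*G$ with $G\times\fg^*$ so that the Liouville form is $\langle\xi,g^{-1}dg\rangle$, and $\ft^*$ with the weight zero part of $\fg^*$. We write $\xi(\lambda)$ for the value of $\xi$ on the derivative of a cocharacter $\lambda$. The cocharacter $\sum\lambda_i$ is central, so the linear function
$$\tau(\xi)=\sum_i\xi(\lambda_i)$$
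on $\fg^*$ is $G$-invariant. The next proposition applies to any $W$-stable family $\underline\lambda$.

\begin{proposition}\label{euler}
There is a unique invariant polynomial $D$ on $\fg^*$, and a unique equivariant morphism $h$ from $\Omega=\{D\neq0\}$ to $G$, both defined over $\cO$, which are given on $\ft^*$ by
$$D(\xi)=\prod_i\xi(\lambda_i),\qquad h(\xi)=\pl\big(\xi(\lambda_1),\ldots,\xi(\lambda_r)\big).$$
They have the following properties.
\begin{enumerate}
\item The element $h(\xi)$ fixes $\xi$, and $\langle\xi,h^{-1}dh\rangle=d\tau$.
\item Let $\xi\in\fu_P^\perp$ have restriction $\xi_L$ to $\mathrm{Lie}(L)$, and let $D_L,\Omega_L,h_L$ be attached to $L$ and $\underline\lambda$. Then $D(\xi)=D_L(\xi_L)$. If $\xi\in\Omega$, then $h(\xi)\in h_L(\xi_L)U_P$.
\end{enumerate}
\end{proposition}

\begin{proof}
First consider characteristic zero. The data are defined over $\mathbb{Q}$, so we may work over $\mathbb{C}$. Chevalley's theorem gives $D$, and $W$-equivariance defines $h$ on the regular semisimple elements of $\Omega$. Let $\xi_0\in\ft^*$ be conjugate to the semisimple part of a given point of $\Omega$. Choose a branch of the logarithm near the finite set $\{\xi_0(\lambda_i)\}$. As in \cite{T18}, consider
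$$S(\xi)=\sum_i\xi(\lambda_i)\big(\log\xi(\lambda_i)-1\big).$$
This function is holomorphic and $W$-invariant near $W\xi_0$. It descends to $\ft^*/W$, and so extends to an invariant holomorphic function on an invariant neighborhood of the given point. The holomorphic map $\xi\mapsto\exp(dS(\xi))$ is equivariant and agrees with $h$ on $\ft^*$. So the rational map $h$ is regular on $\Omega$.

Since $\fg^*$ is normal and $G$ is affine, it remains to exclude poles of $D$ and $h$ along the special fiber. Suppose that the derived group of $G$ is simply connected. Then no coroot is divisible by $p$. The action map $G\times\ft^*\to\fg^*$ is smooth where all $\xi(\alpha^\vee)$ are invertible, and this locus meets the special fiber. The pullbacks of $D$ and $h$ have no poles there, so neither do $D$ and $h$.

In general, choose a central extension $\tilde G$ of $G$ by a split torus, with simply connected derived group. The stabilizer in $W$ of a cocharacter $\lambda$ is generated by the reflections $s_\alpha$ with $\langle\alpha,\lambda\rangle=0$, and these fix any lift of $\lambda$. Hence $\underline\lambda$ lifts to a $W$-stable family for $\tilde G$. We obtain $D$ and $h$ by restricting $\tilde D$ and $\tilde h$ to $\fg^*\subset\tilde\fg^*$ and projecting to $G$.

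Uniqueness and the identities (1) and (2) may be checked generically in characteristic zero. A generic element of $\fg^*$ is $G$-conjugate into $\ft^*$, and a generic element of $\fu_P^\perp$ is $P$-conjugate into $\ft^*$. This gives everything except the formula for $d\tau$. For that we use
\begin{equation}\label{conjugation}
(\gamma g\gamma^{-1})^{-1}d(\gamma g\gamma^{-1})=\Ad(\gamma)\big(g^{-1}dg+(\Ad(g^{-1})-1)\gamma^{-1}d\gamma\big).
\end{equation}
Since $h(\xi)$ fixes $\xi$, the pullback of $\langle\xi,h^{-1}dh\rangle$ to $G\times\Omega_T$ is $\sum\xi(\lambda_i)\,d\log\xi(\lambda_i)=d\tau$.
\end{proof}

Thus
$$\Lambda_G=\{(h(\xi),\xi):\xi\in\Omega\}$$
is an affine Legendrian over $G$, whose special fiber is irreducible or empty.

Let $\theta_G$ be the sum of the positive roots, and put $b_i=\langle\theta_G,\lambda_i\rangle$. As $\theta_G$ is even on coroots, the parity of $b_i$ depends only on the $W$-orbit of $\lambda_i$. Let $E_G$ be the invariant polynomial attached by Proposition \ref{euler} to the subfamily where $b_i$ is even. It divides $D$. We put
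$$\nu_G=\frac{d\xi}{E_G(\xi)}\otimes\mathrm{vol}_G.$$
Here and below, $d\xi$ and the invariant volume forms on groups and homogeneous spaces are generators over $\mathbb{Z}$, hence well defined up to sign.

\begin{proposition}\label{orientation}
The trivialization $\nu_G$ is an orientation of $\Lambda_G$.
\end{proposition}

\begin{proof}
There is nothing to prove for odd $p$. For $p=2$ see Appendix \ref{two}.
\end{proof}

\begin{definition}\label{gamma}
The $\gamma$-sheaf on $G_R$ is $\Phi_{G,\rho}=\cQ(\Lambda_G)$, for the orientation $\nu_G$.
\end{definition}

The following calculation recovers the character $\kappa$ from $\nu_G$.

\begin{lemma}\label{sign}
The map $q$ of \eqref{rs-family}, the function $\tr$ and $C=Z(\Gamma_\tr,q)$ form an open generating family of $\Lambda_G$, with $C=h^{-1}(G^\rs)$. The local system $[(\nu_G)_C]$ is the pullback of $\kappa$.
\end{lemma}

\begin{proof}
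We work on the $W$-cover of $V^\rs$, with the volume form $\mathrm{vol}=\mathrm{vol}_{G/T}\wedge\bigwedge d\log x_i$. Put $t=\pl(x)$, and write the covector at $\gamma t\gamma^{-1}$ as $\Ad^*(\gamma)\xi$. By \eqref{conjugation}, the equations of $Z(\Gamma_\tr,q)$ are
$$(\alpha(t)^{-1}-1)\,\xi|_{\fg_\alpha}=0\ \text{ for all roots }\alpha,\qquad\xi(\lambda_i)=x_i.$$
They are transverse, and they say that $\xi\in\ft^*$, that $x$ is determined by $\xi$, and that $t=h(\xi)$. Conversely, $h(\xi)\in T^\rs$ forces $\xi\in\ft^*$, because $h(\xi)$ fixes $\xi$. This proves the first assertion.

The map $G/T\times\ft^*\to\fg^*$ has Jacobian $\pm\prod_\alpha\xi(\alpha^\vee)$. By \eqref{adjunction},
$$(\nu_G)_C=\pm\frac{D}{E_G}\prod_\alpha\xi(\alpha^\vee)\big(\alpha(t)^{-1}-1\big)\cdot\mathrm{vol}^{\otimes2}.$$
Since $\theta_G(t)=\prod\xi(\lambda_i)^{b_i}$, this equals $\pm(s_1s_2\,\mathrm{vol})^{\otimes2}$, where
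$$s_1=\prod_{\alpha>0}\xi(\alpha^\vee),\qquad s_2=\prod_{\alpha>0}(\alpha(t)-1)\prod_i\xi(\lambda_i)^{-\lfloor b_i/2\rfloor}.$$
Let $\beta$ be a simple root. The reflection $s_\beta$ multiplies the first product in $s_2$ by $-\beta(t)^{-1}$. It multiplies the second by $\beta(t)$, because $\langle\theta_G,s_\beta\lambda_i\rangle=b_i-2\langle\beta,\lambda_i\rangle$. So $W$ acts by its sign character on each of $s_1$, $s_2$ and $\mathrm{vol}_{G/T}$. It acts on $\bigwedge d\log x_i$ by the sign of the permutation. Hence it acts on the square root $s_1s_2\,\mathrm{vol}$ by $\kappa$.
\end{proof}

\section{Proof of Theorem \ref{main}}

The complex $\Phi_{G,\rho}$ is perverse by Lemma \ref{sharp}(3). Let $\Gamma_0\subset T^*G$ be the zero section, oriented by $\mathrm{vol}_G^{\otimes2}$. By \eqref{conjugation} and Proposition \ref{euler}(1), the automorphism $(\gamma,g)\mapsto(\gamma,\gamma g\gamma^{-1})$ of $G\times G$ preserves the oriented Legendrian $\Gamma_0\times\Lambda_G$. It therefore preserves $\overline{\mathbb{Q}}_\ell\boxtimes\Phi_{G,\rho}$ up to isomorphism. As $G_R$ is connected, $\Phi_{G,\rho}$ is equivariant.

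\medskip
(1) Orient $\Gamma_\tr\subset T^*\Gm^r$ by $(\bigwedge d\log x_i)^{\otimes2}$. The equations of $Z(\Gamma_\tr,\pl)$ are $\xi(\lambda_i)=x_i$. They are transverse and define $\Lambda_T$, and \eqref{adjunction} gives the orientation $(d\xi/D_T)\otimes\mathrm{vol}_T$. This is $\nu_T$, since $\theta_T=0$. So $\Psi_\rho\simeq\Phi_{T,\rho}$ by Proposition \ref{functoriality}.

By Lemma \ref{sign} and Proposition \ref{quantization}, the restriction of $\cK_{\Lambda_G}$ over $G^\rs$ is
$$q_\sharp\big(\cL(\tr)\otimes\kappa^{\otimes n}\big)[n\dim V^\rs].$$
Lemma \ref{sharp}(2) now gives $j^*\Phi_{G,\rho}\simeq\Phi^\rs_\rho$.

\medskip
(2) Let $D_\sigma$ be the invariant polynomial of the family in which each $\lambda_i$ is repeated $\langle\sigma,\lambda_i\rangle$ times. Then $\sigma\circ h=D_\sigma$, and $D$ divides $D_\sigma$. The closed subscheme $\{\sigma(g)=D_\sigma(\xi)\}$ of $T^*G$ thus contains $\Lambda_G$ and lies in $G\times\Omega$. As $\Lambda_G$ is closed in $G\times\Omega$, it is closed in $T^*G$. By Lemma \ref{sharp}(3), $\Phi_{G,\rho}$ is simple or zero. A simple perverse sheaf is the intermediate extension of any nonzero restriction to an open set.

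The differential of $h_T$ at $\xi=d\sigma$ is $\sum_i\lambda_i\otimes\lambda_i/\langle\sigma,\lambda_i\rangle$. If the weights span, this rational matrix is positive definite, hence invertible modulo almost every $p$. For such $p$, the map $h_T$ is dominant on special fibers, so $h^{-1}(G^\rs)$ has nonempty special fiber. Then $\Phi^\rs_\rho\neq0$ by Proposition \ref{quantization} and Lemma \ref{sharp}(3).

\medskip
(3) We compare $\pi_{P,*}\Lambda_G$ with $i_{L,*}\Lambda_L$. Write covectors on $G/U_P$ as classes $[g,\xi]$ with $\xi\in\fu_P^\perp$, where $[gu,\xi]=[g,\Ad^*(u)\xi]$ for $u\in U_P$. By Proposition \ref{euler}(2), we have $\Omega\cap\fu_P^\perp=\Omega_L\times\mathfrak{p}^\perp$.

The equations of $Z(\Lambda_L,i_L)$ prescribe the restriction $\eta_L$ of a covector $\eta\in\fu_P^\perp$. They are transverse, and give the Legendrian
$$\{[h_L(\eta_L),\eta]:\eta\in\Omega\cap\fu_P^\perp\},\quad\text{oriented by}\quad\frac{d\eta}{E_L(\eta_L)}\otimes\mathrm{vol}_{G/U_P}.$$
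The equations of $Z(\Lambda_G,\pi_P)$ are transverse as well, because $\xi$ is a coordinate system on $\Lambda_G$. They give
$$\{[h(\xi),\xi]:\xi\in\Omega\cap\fu_P^\perp\},\quad\text{with}\quad\frac{d\xi}{E_G(\xi)}\otimes\mathrm{vol}_{G/U_P},$$
where $d\xi$ is now the volume form of $\fu_P^\perp$. By Proposition \ref{euler}, $h(\xi)=h_L(\xi_L)u$ with $u\in U_P$, and $h(\xi)$ fixes $\xi$. Therefore
$$[h(\xi),\xi]=[h_L(\xi_L),\eta],\qquad\eta=\Ad^*(u)\xi=\Ad^*(h_L(\xi_L))^{-1}\xi.$$
The map $\xi\mapsto\eta$ is a linear automorphism of the vector bundle $\Omega_L\times\mathfrak{p}^\perp$ over $\Omega_L$, and it preserves $\tau$. So the two Legendrians coincide.

It remains to compare the orientations. Let $\theta_P=\theta_G-\theta_L$, the determinant of the action of $L$ on $\mathfrak{p}^\perp$. Then $d\eta=\theta_P(h_L(\xi_L))^{-1}d\xi$. The ratio of the orientations is thus $\theta_P(h_L)E_L/E_G$, an $L$-invariant unit on $\Omega_L$. Its restriction to $\ft^*$ is $\prod\xi(\lambda_i)^{c_i}$, where $c_i$ depends only on the $W_L$-orbit of $\lambda_i$ and
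$$c_i\equiv\langle\theta_P,\lambda_i\rangle+\big(1+\langle\theta_L,\lambda_i\rangle\big)-\big(1+\langle\theta_G,\lambda_i\rangle\big)\equiv0\pmod 2.$$
Proposition \ref{euler}, applied to each $W_L$-orbit, shows that the ratio is the square of a unit. Applying Proposition \ref{functoriality} twice, we get
$$\pi_{P,!}\Phi_{G,\rho}\simeq\cQ(\pi_{P,*}\Lambda_G)\simeq\cQ(i_{L,*}\Lambda_L)\simeq i_{L,*}\Phi_{L,\rho|_{\check L}}.$$

\medskip
(4) Denote the objects attached to $\rho'$ by a prime, and let $\mu:G\times G\to G$ be the multiplication. The equations of $Z(\Lambda_G\times\Lambda'_G,\mu)$ in $(\xi_1,\xi_2,\xi)\in\Omega\times\Omega'\times\fg^*$ are
$$\xi_1=\Ad^*(h'(\xi_2))\xi,\qquad\xi_2=\xi.$$
Their Jacobian matrix in $(\xi_1,\xi_2)$ is unipotent, and they amount to $\xi_1=\xi_2=\xi$. So $\mu_*(\Lambda_G\times\Lambda'_G)$ is the graph of $hh'$ over $\Omega\cap\Omega'$, with the function $\tau+\tau'$ and the orientation $(d\xi/E_GE'_G)\otimes\mathrm{vol}_G$. This is the oriented Legendrian of $\rho\oplus\rho'$, and Proposition \ref{functoriality} completes the proof. \qed

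\appendix

\section{The orientation in characteristic two}\label{two}

We prove Proposition \ref{orientation}, assuming as we may that $\Omega_k\neq\emptyset$. The family of Lemma \ref{sign} does not suffice, because its special fiber can be empty.

Let $\tilde G\to G$ be the extension used in Proposition \ref{euler}. This map is transverse to $\Lambda_{\tilde G}$, with $Z=\tilde\Omega\cap\fg^*=\Lambda_G$. The integers $b_i$ are the same for both groups, so \eqref{adjunction} takes $\nu_{\tilde G}$ to $\nu_G$. By Proposition \ref{functoriality} we may assume that the derived group of $G$ is simply connected.

Let $U^-$ be the unipotent group opposite to $U$. Take
$$V=U^-\times\Gm^r\times U,\qquad q(\gamma,x,u)=\gamma\,tu\,\gamma^{-1},\qquad f=\tr(x),$$
where $t=\pl(x)$. Write the covector as $\Ad^*(\gamma)\xi$. By \eqref{conjugation}, after a unipotent change of equations, $Z(\Gamma_f,q)$ is defined by
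$$\xi|_\fu=0,\qquad\xi(\lambda_i)=x_i,\qquad\big(\Ad^*(tu)\xi-\xi\big)|_{\fu^-}=0.$$
Given the first equation, the last one says that $tu$ fixes $\xi$.

Let $C$ be the open subset where $s_1=\prod_{\alpha>0}\xi(\alpha^\vee)$ is invertible. There, filtering by the height of roots shows that $u\mapsto\Ad^*(u)\xi$ is an isomorphism from $U$ onto $\xi+\mathfrak{b}^\perp$, with Jacobian $\pm s_1$. So the last equation has Jacobian $\pm\theta_G(t)s_1$ in $u$, and it has a unique solution. By Proposition \ref{euler} this solution is $tu=h(\xi)$. Thus $q$ is transverse along
$$C=U^-\times\{\xi\in\Omega\cap\fu^\perp:s_1(\xi)\neq0\}.$$
The map $C\to\Lambda_G$ is $(\gamma,\xi)\mapsto\Ad^*(\gamma)\xi$. By the same filtration it has Jacobian $\pm s_1$, so it is \'etale. We have a generating family, and \eqref{adjunction} gives
$$(\nu_G)_C=\pm s_1^2\,\theta_G(t)\frac{D}{E_G}\,\mathrm{vol}_V^{\otimes2}=\pm\Big(s_1\prod_i\xi(\lambda_i)^{\lceil b_i/2\rceil}\,\mathrm{vol}_V\Big)^{\otimes2},$$
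which is unramified.

Finally $C_k\neq\emptyset$. Indeed, no coroot is divisible by $p$, so $s_1\neq0$ modulo $p$ and the conjugates of $\ft^*_k$ are dense in $\fg^*_k$; in particular $\Omega_k$ meets $\ft^*_k$. Lemma \ref{one-family} concludes the proof. \qed

\section{The case of a field}\label{field}

We deduce the case $n=1$ of Theorem \ref{acyclicity} from the literature. All groups are now taken over $k$. We use the vanishing theorem of Chen \cite{C22}, extended to all characteristics in \cite[\S5.7]{BITV23}; see also \cite[\S1.3]{BD23}.

\begin{theorem}
Let $\mathcal{F}$ be a $W$-equivariant complex on $T$. Suppose that for every Kummer local system $\chi$, the stabilizer of $\chi$ in $W$ acts on $\mathrm{H}^*_c(T,\mathcal{F}\otimes\chi)$ by the sign character. Then $\mathrm{H}^*_c(gU,\mathrm{Ind}_T^G(\mathcal{F})^W)=0$ for all $g\notin B$.
\end{theorem}

As observed in \cite{C19}, this applies to $\Psi_\rho$. Indeed, $\mathrm{H}^*_c(T,\Psi_\rho\otimes\chi)$ is the tensor product of the lines $\mathrm{H}^1_c(\Gm,\cL\otimes\lambda_i^*\chi)$, which have odd degree. An element of the stabilizer acts by the sign of its permutation of the factors, and after the twist by $\kappa$ it acts by its sign in $W$. This settles the case $P=B$, and by equivariance that of every Borel subgroup.

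For general $P$, fix $g\notin P$ and consider the complex on $L$ given by
$$A(l)=\int_{u\in U_P}\Phi_{G,\rho}(glu).$$
No Borel subgroup of $P$ contains $g$. So $A$ is acyclic on the unipotent radical of every Borel subgroup of $L$. Integrating over the flag variety of $L$, we get $\mathrm{H}^*_c(L,A\otimes\mathrm{Spr}_L)=0$, where $\mathrm{Spr}_L$ is the Springer sheaf. The skyscraper sheaf at $1$ is a direct summand of $\mathrm{Spr}_L$. Hence $A(1)=0$, as required. \qed

\end{document}
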